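\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}

\theoremstyle{definition}
\newtheorem*{quesF}{Question F}
\newtheorem{example}{Example}[section]

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hW}{\hat{W}}
\DeclareMathOperator{\Zen}{Z}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aff}{Aff}

\title{Sections of finite groups of large $p$-length}
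\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every finite $p$-group is a section of every finite $p$-soluble group of
sufficiently large $p$-length. More precisely, $p$-length
$17d\lceil\log_2r\rceil$ forces all $r$-generator $p$-groups with trivial
$(d+1)^{st}$ dimension subgroup, and for every prime $p$ this is best possible
up to a constant factor (Thm.~A). The group $\UT_n(\F_p)$ is forced by a
$p$-length linear in $n$ (Thm.~B), and so is its natural module (Thm.~C).
Hence any law of a Sylow $p$-subgroup bounds the $p$-length, as asked by
J.~S.~Wilson, and it suffices that the values of a word act with bounded height
on the elements of order $p$, or of order at most $4$ if $p=2$ (Thm.~D).
In an arbitrary finite group a missing $p$-section bounds the non-$p$-soluble
length (Thm.~E).
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
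Let $G$ be a finite $p$-soluble group, let $\ell_p(G)$ be its $p$-length, and let
$P\in\Syl_p(G)$. A group $X$ is {\it involved} in $G$, or is a {\it section} of
$G$, if it is isomorphic to a quotient of a subgroup of $G$. A $p$-group is
involved in $G$ if, and only if, it is involved in $P$.

Which properties of $P$ bound $\ell_p(G)$? This question goes back to P.~Hall and
G.~Higman \cite{hh}, who gave bounds in terms of the exponent and of the derived
length of $P$ for $p$ odd. The best bounds for $p=2$ are due to E.~G.~Bryukhanova
(see \cite{br1}, \cite{br2}). J.~Gonz\'alez-S\'anchez and T.~S.~Weigel proved that
$\ell_p(G)\leq1$ if $p$ is odd and $P$ is {\it $p$-central of height $p-2$}, i.e.,
$\Omega_1(P)\leq\zeta_{p-2}(P)$ (see \cite[Thm.~E]{gw}). E.~I.~Khukhro \cite{kh1}
found a bound for arbitrary height, and other power-commutator conditions were
treated in \cite{gs}. J.~S.~Wilson asked whether every non-trivial law of $P$
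bounds $\ell_p(G)$ (see \cite[Problem~9.68]{kour}). Special cases can be found in
\cite{ks1}. The analogous problem for the non-$p$-soluble length
(see \cite[Problem~1.3]{ks2}) was solved for $p=2$ by F.~Fumagalli, F.~Leinen and
O.~Puglisi \cite{flp}.

We answer the question for all properties which pass to sections: such a property
bounds the $p$-length as soon as there is one finite $p$-group which fails to
have it. Let
\begin{equation}
\label{eq:dim}
D_n(X)=\textstyle{\prod_{ip^j\geq n}\gamma_i(X)^{p^j}}
\end{equation}
denote the $n^{th}$ dimension subgroup of $X$ in characteristic $p$. For a finite
$p$-group $X$ this series reaches $1$. Our main result is the following
(see \S\ref{ss:free}).

\begin{thmA}
Let $p$ be a prime, let $r\geq2$ and let $d\geq1$.
\begin{itemize}
\item[(a)] A finite $p$-soluble group $G$ with
\begin{equation}
\label{eq:A}
\ell_p(G)\geq 17\,d\,\lceil\log_2r\rceil
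\end{equation}
involves every $r$-generator finite $p$-group $X$ with $D_{d+1}(X)=1$.
\item[(b)] If all finite soluble groups of $p$-length $\ell$ involve all these
groups $X$, then $\ell>\frac13\,d\log_tr$, where $t=\max\{p,3\}$.
\end{itemize}
\end{thmA}

For instance, $p$-length $17m\lceil\log_2m\rceil$ forces every group of exponent
$p$ and order $p^m$, $m\geq2$.

\begin{example}
\label{ex:rank}
Omitting a section is a strictly weaker condition than satisfying a law. For $p$
odd the finite quotients of the first congruence subgroup of $\SL_2(\Z_p)$ do not
involve $C_p^4$. They have no common law, as this congruence subgroup contains a
non-abelian free group.
\end{example}

For the unitriangular groups the logarithmic factor is not needed. Put
\begin{equation}
\label{eq:c}
c_2=7,\qquad c_3=5,\qquad c_p=2\quad\text{for $p\geq5$.}
\end{equation}

\begin{thmB}
Let $n\geq3$, and let $G$ be a finite $p$-soluble group with
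$\ell_p(G)\geq c_p(n-3)+2$. Then $G$ involves $\UT_n(\F_p)$.
\end{thmB}

Hall and Higman's results rest on a lower bound for the Jordan blocks of a single
$p$-element in a $p$-soluble linear group. The next theorem is a
non-commutative counterpart (see \S\ref{ss:ut}).

\begin{thmC}
Let $n\geq2$, let $G$ be a finite $p$-soluble group with $O_p(G)=1$ and
$\ell_p(G)>c_p(n-2)$, and let $V$ be a faithful $\F_p[G]$-module. Then there are a
$p$-subgroup $H\leq G$ and an $n$-dimensional $H$-subquotient of $V$ on which $H$
induces the full group $\UT_n(\F_p)$.
\end{thmC}

Let $w\neq1$ be an element of a free group $F$ of finite rank. Its {\it degree}
is the integer $\delta$ such that $w\in D_\delta(F)\setminus D_{\delta+1}(F)$. It
does not exceed the length of $w$. Part (a) of the following theorem solves
Wilson's problem. Part (b) weakens the hypothesis to one which also covers, for
$p$ odd, the $p$-central groups of height $k$ (see \S\ref{ss:laws}).

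\begin{thmD}
Let $G$ be a finite $p$-soluble group, let $P\in\Syl_p(G)$, and let $w$ be a word
of degree $\delta$.
\begin{itemize}
\item[(a)] If $w$ is a law in $P$, then $\ell_p(G)\leq c_p(\delta-1)$.
\item[(b)] Let $k\geq1$. If $[x,_{(k)}y]=1$ for every value $y$ of $w$ in $P$ and
every $x\in P$ with $x^p=1$ (with $x^4=1$ if $p=2$), then
$\ell_p(G)\leq c_p(k\delta-1)+1$.
\end{itemize}
\end{thmD}

Every finite group has a normal series in which each factor is $p$-soluble or a
direct product of non-abelian simple groups of order divisible by $p$. The least
possible number of factors of the second kind is its {\it non-$p$-soluble
length}. Combining Theorem~A with a result of E.~I.~Khukhro and P.~Shumyatsky one
obtains the following, which settles \cite[Problem~1.3]{ks2} for all primes. It is
the only statement in this paper which depends on the classification of the finite
simple groups.

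\begin{thmE}
Let $X$ be an $r$-generator finite $p$-group with $D_{d+1}(X)=1$, $r\geq2$,
$d\geq1$. A finite group which does not involve $X$ has non-$p$-soluble length
less than $34\,d\,\lceil\log_2r\rceil$.
\end{thmE}

The proofs use two operations on a module $E$ for a $p$-group $X$. One replaces
$E$ by $E\oplus E$, the other by the affine module of $E\rtimes X$. We show that
each of them can be carried out inside an arbitrary soluble linear group at a
bounded cost in $p$-length. In Section~\ref{s:lin} linear representations are
replaced by permutation representations, and in Section~\ref{s:perm} the two
operations are found in permutation modules.

Theorem~A is sharp for the class of groups it describes, but not for each of its
members. By \cite{hh} and \cite{br1}, the cyclic group of order $p^m$ is already
forced by a $p$-length linear in $m$. Likewise, Theorem~D does not recover the
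classical bounds for the exponent and the derived length. We have not been able
to answer the following question.

\begin{quesF}
Is there a constant $C$ such that every finite $p$-soluble group of $p$-length at
least $Cm$ involves every group of order $p^m$?
\end{quesF}

{\it Notations and basic definitions.} From now on all groups other than free
groups are finite, and modules are finite left modules over $\F_p$. The prime $p$
is fixed, and we write $\ell=\ell_p$ and $c=c_p$. If $G$ acts on a set or a module
$V$, then $G^V$ is the group induced on $V$. By $O_{(i)}(G)$ we denote the largest
normal subgroup of $p$-length at most $i$ of the $p$-soluble group $G$. The
commutator $[x,_{(k)}y]$ is left normed, with $k$ entries $y$.

For $G$-modules $V'$ and $V$ we write $V'\preceq_GV$ if $V'$ is isomorphic to a
subquotient of $V$ after restriction to one, and hence to every, Sylow
$p$-subgroup of $G$. This relation is transitive. It is preserved by direct sums,
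by restriction to subgroups and by inflation. For a $G$-module $M$ the
{\it affine module} $\Aff(M)=M\oplus\F_pu$ is the module for $M\rtimes G$ given by
\begin{equation}
\label{eq:aff}
(m,g)(v+\alpha u)=gv+\alpha m+\alpha u .
\end{equation}

\section{The $p$-length}
\label{s:prel}

\subsection{Known results}
\label{ss:known}
The $p$-length is subadditive in extensions, and the $p$-length of a subdirect
product is the maximum of the $p$-lengths of the factors. If $M\neq0$ is a
faithful module for the $p$-soluble group $S$, then
\begin{equation}
\label{eq:semi}
\ell(M\rtimes S)=1+\ell(S/O_p(S)).
\end{equation}
Conversely, passing to a smallest quotient of the same $p$-length one obtains the
following (see \cite[Kap.~VI, \S6]{hup}).

\begin{lemma}
\label{lem:quot}
A $p$-soluble group $G$ with $\ell(G)\geq1$ has a quotient $M\rtimes G_0$, where
$M$ is a faithful irreducible $\F_p[G_0]$-module and $\ell(G_0)=\ell(G)-1$.
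\end{lemma}

We will use three classical theorems.

\begin{thm}[P.~Hall, G.~Higman {\cite[Thm.~B]{hh}}]
\label{thm:hh}
Let $G$ be a $p$-soluble linear group in characteristic $p$ with $O_p(G)=1$. Then
the minimal polynomial of an element of order $p$ has degree at least $p-1$.
\end{thm}

\begin{thm}[B.~Hartley {\cite{hart}, see also \cite[Thm.~2.3]{kh2}}]
\label{thm:hart}
An abelian normal subgroup of a Sylow $p$-subgroup of a $p$-soluble group $G$ lies
in $O_{(2)}(G)$ if $p=3$, and in $O_{(3)}(G)$ if $p=2$.
\end{thm}

\begin{thm}[B.~Huppert {\cite{hup2}, see also \cite[Thm.~6.8]{mw}}]
\label{thm:hup}
Let $q$ be a prime, and let $G\leq\GL_n(\F_q)$ be soluble and transitive on the
non-zero vectors. Then the quotient of $G$ by its Fitting subgroup is metacyclic.
In particular, $\ell(G)\leq2$.
\end{thm}

\subsection{Soluble subgroups}
\label{ss:sol}
The next lemma allows us to work with soluble groups.

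\begin{lemma}
\label{lem:sol}
Let $G$ be a $p$-soluble group of $p$-length $m$.
\begin{itemize}
\item[(a)] $G$ has a soluble subgroup $S$ with $\ell(S)=m$.
\item[(b)] If $O_p(G)=1$, then $S$ can be chosen such that $\ell(S/O_p(S))=m$.
\end{itemize}
\end{lemma}

\begin{proof}
A minimal supplement to a normal subgroup meets it in a nilpotent group. Hence
every soluble subgroup of a quotient is the image of a soluble subgroup. By
Lemma~\ref{lem:quot} and \eqref{eq:semi}, statement (b) for $m-1$ thus implies (a)
for $m$. The case $m=0$ being trivial, it remains to deduce (b) from (a) for
$m\geq1$.

Put $K=O_{p'}(G)$, so that $C_G(K)\leq K$. By (a), there is a soluble subgroup
$T/K$ of $G/K$ of $p$-length $m$. Let $Y/K$ be the smallest normal subgroup of
$T/K$ with $\ell(T/Y)<m$, and let $R\in\Syl_p(Y)$. Then $R\neq1$. As $K$ is
generated by its $R$-invariant Sylow subgroups, $R$ acts non-trivially on one of
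them, say $Q$. Put $N=N_T(Q)$, so that $T=KN$. Let $S_1$ be a soluble supplement
to $K\cap N$ in $N$. Then $S=QS_1$ is soluble, and $T=KS$.

Let $Y_1$ be the smallest normal subgroup of $S$ with $\ell(S/Y_1)<m$. Then
$Y_1K=Y$, so $Y_1$ contains a Sylow $p$-subgroup of $Y\cap N$. This subgroup is
conjugate to $R$ in $N$, and therefore does not centralize $Q$. As $O_p(S)$
centralizes $Q$, one has $Y_1\not\leq O_p(S)$, i.e., $\ell(S/O_p(S))=m$.
\end{proof}

\section{Permutation modules in soluble linear groups}
\label{s:lin}
In this section we show that an irreducible module of a soluble group contains,
from the point of view of a Sylow $p$-subgroup, an almost faithful permutation
module of the whole group (see Prop.~\ref{prop:perm}).

\subsection{Direct sums and tensor products}
\label{ss:tensor}

\begin{lemma}
\label{lem:sum}
Let $V=\bigoplus_{x\in\Lambda}V_x$ be a $G$-module, where $\Lambda$ is a $G$-set,
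$V_x\neq0$ and $gV_x=V_{gx}$. Then $\F_p[\Lambda]\preceq_GV$.
\end{lemma}

\begin{proof}
Let $P\in\Syl_p(G)$. For one point $x$ of each $P$-orbit choose a non-zero vector
of $V_x$ fixed by $P_x$. These vectors generate a $P$-submodule isomorphic to
$\F_p[\Lambda]$.
\end{proof}

The following fact is well known. For $p$ odd it is a special case of a theorem of
D.~Gluck \cite{gl}.

\begin{lemma}
\label{lem:col}
Let $P$ be a $p$-group acting faithfully on a set $\Lambda$. Put $b=2$ if $p$ is
odd, and $b=3$ if $p=2$. Then some map $\Lambda\to\{1,\dots,b\}$ has trivial
stabilizer in $P$.
\end{lemma}

\begin{proof}
We may treat each orbit separately and enlarge $P$. Thus let $P$ be the $i$-fold
iterated wreath product of $C_p$, acting on $p^i$ points. The number $b_i$ of its
regular orbits on such maps satisfies $b_0=b$ and $b_{i+1}=(b_i^p-b_i)/p$. Hence
$b_i\geq b$ for all $i$.
\end{proof}

\begin{lemma}
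\label{lem:tensor}
Let $P\leq\GL(V)$ be a $p$-group, $V\neq0$, and let $\Lambda$ be a $P$-set with
kernel $P_0$. Let $\cA_x$, $x\in\Lambda$, be pairwise commuting unital subalgebras
of $\End(V)$ such that $g\cA_xg^{-1}=\cA_{gx}$ for $g\in P$. Assume that $\cA_x$ is
a full matrix algebra of degree $n_x$ over a finite field, where $n_x>1$ is prime
to $p$. Then $\F_p[P/P_0]\preceq_PV$.
\end{lemma}

\begin{proof}
The maximal chains $0<J_{x,1}<\dots<J_{x,n_x}=\cA_x$ of right ideals correspond to
the complete flags of a vector space of characteristic $p$. Their number is
congruent to $1$ modulo $p$, so $P_x$ fixes one of them. Hence we can choose the
chains such that $gJ_{x,i}g^{-1}=J_{gx,i}$ for all $g\in P$. Choose orthogonal
primitive idempotents $e_{x,1},\dots,e_{x,n_x}$ of $\cA_x$ with
$J_{x,i}=(e_{x,1}+\dots+e_{x,i})\cA_x$. Order the set of maps $f$ on $\Lambda$ with
$f(x)\in\{1,\dots,n_x\}$ pointwise, and put
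\begin{equation}
V(f)=\Bigl(\prod_{x}e_{x,f(x)}\Bigr)V,\qquad
V[f]=\Bigl(\prod_{x}J_{x,f(x)}\Bigr)V=\bigoplus_{f'\leq f}V(f').
\end{equation}
The space $V$ is the direct sum of the $V(f)$. These are permuted transitively by
suitable units of the algebras $\cA_x$, and hence are non-zero. Moreover,
$gV[f]=V[gf]$ for $g\in P$.

Since $n_x\geq3$ if $p=2$, Lemma~\ref{lem:col} yields a map $f$ with stabilizer
$P_0$. Let $V^+$ be the sum of the $V[gf]$, $g\in P$, and let $V^-$ be the sum of
the $V[f']$ with $f'<gf$ for some $g\in P$. Both are $P$-submodules. Distinct maps
in the orbit of $f$ have the same sum of values, so they are incomparable. Thus
$V^+/V^-$ is the direct sum of the non-zero images of the $V[gf]$, $g\in P/P_0$.
Now apply Lemma~\ref{lem:sum}.
\end{proof}

\subsection{Primitive groups}
\label{ss:prim}

\begin{prop}
\label{prop:prim}
Let $G\leq\GL(V)$ be soluble, irreducible and primitive, and let $P\in\Syl_p(G)$.
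Then $P$ has a normal subgroup $P_0\leq O_{(c-1)}(G)$ such that
$\F_p[P/P_0]\preceq_PV$.
\end{prop}

\begin{proof}
(1) We first recall the structure of $G$, following D.~A.~Suprunenko \cite{sup}.
Let $U$ be a maximal abelian normal subgroup of $G$, and put $C=C_G(U)$. As $V$ is
a homogeneous $U$-module, $U$ spans a field $\F\subseteq\End(V)$. Hence $U$ is
cyclic, and $G/C$ is abelian. Let $W=B/U$ be maximal among the abelian normal
subgroups of $G/U$ contained in $C/U$. Then $\Zen(B)=U$. The group $B$ is nilpotent
and $O_p(G)=1$, so $B$ is a $p'$-group. The commutator defines a non-degenerate
pairing $W\times W\to U$.

One has $C_C(B)=U$, since otherwise $C_C(B)/U$ would contain a non-trivial abelian
normal subgroup of $G/U$, by which $W$ could be enlarged. Therefore $C_C(W)/U$
embeds in $\Hom(W,U)$, which has order at most $|W|$. Thus $C_C(W)=B$. In
particular, $P_1=P\cap C$ acts faithfully on $W$. It preserves the pairing, and
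it contains $P'$.

\noindent
(2) Let $A$ be maximal among the abelian normal subgroups of $P$ contained in
$P_1$. Then $C_{P_1}(A)=A$. For $K\leq A$ with $A/K$ cyclic let $e_K$ be the sum of
the idempotents of the complex linear characters of $A$ with kernel $K$. The $e_K$
are orthogonal idempotents of $\Z[1/p][A]$ with sum $1$, and they are fixed by
$a\mapsto a^{-1}$. Hence $W$ is the orthogonal direct sum of the subgroups
$W_K=e_KW$, and the pairing is non-degenerate on each of them. Let
$\Lambda=\{\,K\mid W_K\text{ is non-trivial}\,\}$. As $K$ centralizes $W_K$, one
has
\begin{equation}
\label{eq:K}
\textstyle{\bigcap_{K\in\Lambda}K=1}
\end{equation}
(if $\Lambda$ is empty, this means that $A=1$).

For $K\in\Lambda$ let $B_K\leq B$ be the preimage of $W_K$, and let $\cA_K$ be its
span in $\End(V)$. These algebras commute pairwise, and they are semi-simple by
Maschke's theorem. Under conjugation by $B_K$, representatives of distinct cosets
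of $U$ in $B_K$ are eigenvectors belonging to distinct characters
$W_K\to\F^\times$. So they form an $\F$-basis of $\cA_K$, and the center of $\cA_K$
is $\F$. Hence $\cA_K$ is a full matrix algebra over $\F$ of degree $|W_K|^{1/2}$.
Let $P_0$ be the kernel of the conjugation action of $P$ on $\Lambda$. By
Lemma~\ref{lem:tensor}, $\F_p[P/P_0]\preceq_PV$.

\noindent
(3) On each cyclic group $A/K$, $K\in\Lambda$, the group $P_0$ induces an abelian
group which centralizes $\Omega_1(A/K)$. From \eqref{eq:K} and $P'\leq P_1$ one
obtains
\begin{equation}
\label{eq:P0}
P_0'\leq C_{P_1}(A)=A,\qquad [\Omega_1(A),P_0]=1 .
\end{equation}
Thus $P_0$ is metabelian. Applying Theorem~\ref{thm:hart} twice, we find
$P_0\leq O_{(6)}(G)$ if $p=2$, and $P_0\leq O_{(4)}(G)$ if $p=3$.

Let $p\geq5$ and $P\neq1$. Identify $P$ with its image in $\bar G=G/O_{p'}(G)$, and
put $R=O_p(\bar G)$, so that $C_{\bar G}(R)\leq R$. By a theorem of J.~G.~Thompson,
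$R$ has a characteristic subgroup $T$ of exponent $p$ on which every non-trivial
$p'$-automorphism of $R$ acts non-trivially (see \cite[Thm.~5.3.13]{gor}). Hence
$\bar G/R$ acts faithfully on the direct sum $V_0$ of the factors of a
$\bar G$-chief series of $T$. By \eqref{eq:P0},
\begin{equation}
[T,P_0,P_0]\leq T\cap P_0'\leq\Omega_1(A),\qquad [T,P_0,P_0,P_0]=1 .
\end{equation}
Thus $(g-1)^3V_0=0$ for all $g\in P_0$. As $p-1>3$, Theorem~\ref{thm:hh} shows that
$P_0\leq R$. Therefore $P_0\leq O_{(1)}(G)$.
\end{proof}

\subsection{Irreducible groups}
\label{ss:irr}

\begin{prop}
\label{prop:perm}
Let $G\leq\GL(V)$ be soluble and irreducible. Then there is a $G$-set $\Delta$ such
that $\F_p[\Delta]\preceq_GV$ and $\ell(G^\Delta)\geq\ell(G)-(c-1)$.
\end{prop}

\begin{proof}
Write $V=\bigoplus_{y\in\Sigma}V_y$, where $G$ permutes the summands transitively
and the stabilizer $G_y$ is irreducible and primitive on $V_y$. Let $Z_y$ be the
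preimage in $G_y$ of $O_{(c-1)}(G_y^{V_y})$. Fix $x\in\Sigma$ and a Hall
$p'$-subgroup $T_x$ of $G_x$, and put $\Delta=G/Z_xT_x$. The fiber $\Delta_y$ of
the natural map $\Delta\to\Sigma$ over $y$ is the $G_y$-set $G_y/Z_yT_y$, where
$T_y$ is a Hall $p'$-subgroup of $G_y$.

The group $G_y/Z_y$ has no non-trivial normal $p'$-subgroup, so the kernel of $G_y$
on $\Delta_y$ is $Z_y$. Hence the kernel of $G$ on $\Delta$ is $\bigcap_yZ_y$. It
embeds in $\prod_yZ_y^{V_y}$, and thus has $p$-length at most $c-1$.

Let $P\in\Syl_p(G)$, let $y\in\Sigma$, and choose $S\in\Syl_p(G_y)$ containing
$P_y$. Since $G_y=ST_y$, the group $S$ is transitive on $\Delta_y$, with point
stabilizer $S\cap Z_y$. By Proposition~\ref{prop:prim}, $\F_p[\Delta_y]$ is a
subquotient of $V_y$ as a module for $S$, and hence for $P_y$. Inducing to $P$ and
summing over the $P$-orbits on $\Sigma$ one obtains $\F_p[\Delta]\preceq_GV$.
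\end{proof}

\section{Subquotients of permutation modules}
\label{s:perm}
If $R$ is a normal subgroup of a group $N$ acting on $\Delta$, we write $\Delta/R$
for the $N/R$-set of $R$-orbits. Note that $\F_p[\Delta/R]$ is a quotient of
$\F_p[\Delta]$.

\subsection{Chief factors}
\label{ss:chief}

\begin{lemma}
\label{lem:frat}
Let $N$ act faithfully on $\Delta$, and let $R\neq1$ be a normal $q$-subgroup of
$N$, $q$ a prime. Then $N$ has a normal subgroup $R_0<R$ such that $R/R_0$ is
elementary abelian and acts faithfully on $\Delta/R_0$.
\end{lemma}

\begin{proof}
Put $R_0=\bigcap_{\omega\in\Delta}R_\omega\Phi(R)$. Some $R_\omega$ is a proper
subgroup of $R$, so $R_0\neq R$. The stabilizer in $R$ of the orbit $R_0\omega$ is
$R_\omega R_0=R_\omega\Phi(R)$, and the intersection of these groups is $R_0$.
\end{proof}

\begin{lemma}
\label{lem:chief}
Let $G$ act faithfully on $\Delta$, and let $W=X/Y$ be a chief factor of $G$ of
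$q$-power order. Then there are a subgroup $N$ containing a Sylow $q$-subgroup of
$G$, and normal $q$-subgroups $R_0<R$ of $N$, with the following properties:
\begin{itemize}
\item[(i)] $N^W=G^W$;
\item[(ii)] $\hW=R/R_0$ is elementary abelian and acts faithfully on $\Delta/R_0$;
\item[(iii)] $\hW$ has a unique maximal $N$-submodule, with quotient isomorphic
to $W$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R_1\in\Syl_q(X)$, and put $N=N_G(R_1)$. Then $N$ contains a Sylow $q$-subgroup
of $G$, and $G=XN$, which gives (i). Let $R$ be minimal among the normal subgroups
of $N$ which lie in $R_1$ but not in $Y$. By (i), $R/(R\cap Y)\simeq W$. Every
normal subgroup of $N$ properly contained in $R$ lies in $R\cap Y$. Now choose
$R_0$ as in Lemma~\ref{lem:frat}.
\end{proof}

\begin{lemma}
\label{lem:layer}
Let $N$ act on $\Delta$, and let $M$ be an elementary abelian normal $p$-subgroup
of $N$ which acts faithfully. Then $\F_p[\Delta]$ has an $N$-subquotient $Y$ with a
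submodule $T$ such that
\begin{itemize}
\item[(i)] $Y/T$ is the trivial module $\F_p$, and $M$ acts trivially on $T$;
\item[(ii)] for $u\in Y\setminus T$ the map $m\mapsto(m-1)u$ is an injective
homomorphism of $N$-modules $M\to T$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U=\F_p[\Delta]$, and let $I$ be the augmentation ideal of $\F_p[M]$. Then
$U/IU=\F_p[\Delta/M]$. Let $T=IU/I^2U$, and let $Y\leq U/I^2U$ be the preimage of
the line spanned by the sum of all points of $\Delta/M$. Then (i) holds. By (i),
the map in (ii) does not depend on $u$, up to a scalar, and is a homomorphism of
$N$-modules. For $O\in\Delta/M$ let $M_O$ be the common stabilizer in $M$ of the
points of $O$. Then $I\F_p[O]/I^2\F_p[O]\simeq M/M_O$. If $u$ is a sum of orbit
representatives, the map in (ii) is the diagonal map $M\to\bigoplus_OM/M_O$, which
is injective.
\end{proof}

From Lemma~\ref{lem:chief} with $q=p$ and Lemma~\ref{lem:layer} one obtains the
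following.

\begin{cor}
\label{cor:chief}
If $G$ acts faithfully on $\Delta$, then $M\preceq_G\F_p[\Delta]$ for every chief
factor $M$ of $G$ of $p$-power order.
\end{cor}

\subsection{Affine modules}
\label{ss:aff}
In Lemma~\ref{lem:layer} a complement to $M$ need not fix any vector of
$Y\setminus T$. A normal $p'$-subgroup of the complement without fixed points on
$M$ removes this obstruction.

\begin{prop}
\label{prop:aff}
Let $G$ be a soluble group acting faithfully on $\Delta$, with $\ell(G)\geq2$. Then
there are a subgroup $N\leq G$ and an epimorphism $N\to M\rtimes G_0$, where $M$ is
a faithful irreducible $\F_p[G_0]$-module and $\ell(G_0)\geq\ell(G)-1$, such that
$\Aff(M)$ is an $N$-subquotient of $\F_p[\Delta]$.
\end{prop}

\begin{proof}
Let $R_1\in\Syl_p(O_{p',p}(G))$, and put $N=N_G(R_1)$. Then $G=O_{p'}(G)N$, so
$\ell(N)=\ell(G)$. Let $K$ be the smallest normal subgroup of $N$ with
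$\ell(N/K)\leq\ell(G)-2$, and put $L=O^p(K)$. Since $K\leq O_{p',p,p',p}(G)$, one
has $L\leq O_{p',p,p'}(G)$. Hence $R=L\cap R_1$ is a normal Sylow $p$-subgroup of
$L$. It is non-trivial, because $\ell(K)\geq2$. Let $Q$ be a complement to $R$ in
$L$. From $L=O^p(L)$ it follows that $R=[R,Q]$. By the Frattini argument,
$N=RN_N(Q)$.

Choose $R_0$ as in Lemma~\ref{lem:frat}, and put $\hM=R/R_0$. Then $\hM=[\hM,Q]$,
so $Q$ has no non-trivial fixed points on $\hM$. Hence $N/R_0=\hM\rtimes S$, where
$S$ is the image of $N_N(Q)$. Let $T<Y$ be the modules given by
Lemma~\ref{lem:layer} for the action of $N/R_0$ on $\Delta/R_0$ and the subgroup
$\hM$. As $\hM$ acts trivially on $T$, the decomposition
\begin{equation}
T=[T,Q]\oplus C_T(Q)
\end{equation}
is $N$-invariant. The image of $\hM$ in $T$ lies in the first summand.

The fixed points of $Q$ on $Y/C_T(Q)$ form a line $\F_pu$ complementing $T/C_T(Q)$.
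This line is $S$-invariant, and so $S$ fixes $u$. The map $m\mapsto(m-1)u$ embeds
$\hM$ in $T/C_T(Q)$. Its image together with $u$ spans a submodule isomorphic to
$\Aff(\hM)$.

Let $M$ be an irreducible quotient of $\hM$, and put $G_0=S^M=N^M$. Then $N$ maps
onto $M\rtimes G_0$, and $\Aff(M)$ is a quotient of $\Aff(\hM)$. As $M=[M,Q]$, the
group $K$ acts non-trivially on $M$. By the definition of $K$, this means that
$\ell(G_0)\geq\ell(G)-1$.
\end{proof}

\subsection{Doubling}
\label{ss:double}

\begin{prop}
\label{prop:double}
Let $G$ be a soluble group acting faithfully on $\Delta$, with $\ell(G)\geq5$. Then
there are a subgroup $N\leq G$ and an irreducible $\F_p[N]$-module $M$ such that
$M\oplus M\preceq_N\F_p[\Delta]$ and $\ell(N^M)\geq\ell(G)-4$.
\end{prop}

\begin{proof}
The Fitting subgroup $\bar F$ of $\bar G=G/O_p(G)$ is a $p'$-group. By Gasch\"utz's
theorem, $\bar F/\Phi(\bar G)$ is a direct product of chief factors on which
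$\bar G/\bar F$ acts faithfully (see \cite[Kap.~III, \S4]{hup}). Hence $G$ has a
chief factor $W$ of $q$-power order, $q\neq p$, with $\ell(G^W)\geq\ell(G)-1$. Let
$N$ and $\hW=R/R_0$ be as in Lemma~\ref{lem:chief}.

Let $\Sigma$ be the set of non-trivial orbits of $\hW$ on $\Delta/R_0$. For
$O\in\Sigma$ let $\hW_O$ be the stabilizer of the points of $O$. Let $\Lambda$ be
the set of pairs $(O,J)$, where $O\in\Sigma$ and $J$ is a hyperplane of $\hW$
containing $\hW_O$. The module $\F_p[O]$ is the regular module of the $p'$-group
$\hW/\hW_O$. So it is the direct sum of a trivial $\hW$-module and, for each
$(O,J)\in\Lambda$, the sum of its irreducible submodules with kernel $J$. All these
summands are non-zero, and $N$ permutes them. By Lemma~\ref{lem:sum},
\begin{equation}
\label{eq:SL}
\F_p[\Sigma]\oplus\F_p[\Lambda]\preceq_N\F_p[\Delta].
\end{equation}

We claim that $\Sigma\sqcup\Lambda$ contains two distinct $N$-orbits
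$\Lambda_1,\Lambda_2$ whose kernels $K_1,K_2$ satisfy
\begin{equation}
\label{eq:K1K2}
\ell\bigl((K_1K_2)^W\bigr)\leq2 .
\end{equation}
Suppose first that $\Lambda$ contains two orbits $\Lambda_1,\Lambda_2$. Let $J_i$ be
the intersection of the hyperplanes which occur in $\Lambda_i$. Since $K_i$
normalizes each of these hyperplanes, it induces an abelian group on $\hW/J_i$. By
Lemma~\ref{lem:chief}(iii), $W$ is a quotient of $\hW/J_i$. Hence $K_1^W$ and
$K_2^W$ are abelian normal subgroups of $N^W$, and their product is nilpotent.

Suppose now that $N$ is transitive on $\Lambda$. Put $\Lambda_1=\Lambda$ and
$\Lambda_2=\Sigma$, so that $K_1\leq K_2$. For $O\in\Sigma$ the stabilizer $N_O$ is
transitive on the hyperplanes of $\hW/\hW_O$. After adjoining the scalars it is
transitive on the non-zero vectors of the dual space. By Theorem~\ref{thm:hup}, it
induces a group of $p$-length at most $2$ on $\hW/\hW_O$. As $K_2=\bigcap_ON_O$ and
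$\hW$ embeds in $\bigoplus_O\hW/\hW_O$, we obtain \eqref{eq:K1K2} in this case too.

By \eqref{eq:K1K2}, $\ell(N/K_1K_2)\geq\ell(N^W)-2\geq\ell(G)-3$. By
Lemma~\ref{lem:quot}, $N/K_1K_2$ has a chief factor $M$ of $p$-power order with
$\ell(N^M)\geq\ell(G)-4$. It is a chief factor both of $N/K_1$ and of $N/K_2$.
Corollary~\ref{cor:chief} gives $M\preceq_N\F_p[\Lambda_i]$ for $i=1,2$, and
\eqref{eq:SL} completes the proof.
\end{proof}

\section{Unavoidable linear $p$-groups}
\label{s:main}

\subsection{The two operations}
\label{ss:ops}
Let $X$ be a $p$-group, and let $E\neq0$ be a faithful $X$-module. We say that
$(X,E)$ {\it occurs} in the $G$-module $V$ if there are a $p$-subgroup $H\leq G$,
an $H$-subquotient $V'$ of $V$ and a linear isomorphism $V'\to E$ carrying $H^{V'}$
onto $X$. This depends only on $G^V$. If $V_1\preceq_GV$, then every pair occurring
in $V_1$ occurs in $V$.

Let $\lambda(X,E)$ be the least integer $m\geq1$ such that $(X,E)$ occurs in $V$
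whenever $G\leq\GL(V)$ is soluble and irreducible with $\ell(G)\geq m$. If there is
no such integer, put $\lambda(X,E)=\infty$. Clearly, $\lambda$ does not increase
when $X$ is replaced by a subgroup or $E$ by a faithful submodule.

\begin{thm}
\label{thm:ops}
Let $E\neq0$ be a faithful module for the $p$-group $X$. Then:
\begin{itemize}
\item[(a)] $\lambda(E\rtimes X,\Aff(E))\leq\lambda(X,E)+c$;
\item[(b)] $\lambda(X,E\oplus E)\leq\lambda(X,E)+c+3$;
\item[(c)] every $p$-soluble group $G$ with $\ell(G)>\lambda(X,E)$ involves
$E\rtimes X$.
\end{itemize}
\end{thm}

\begin{proof}
We may assume that $m=\lambda(X,E)$ is finite. Let $M$ be a faithful irreducible
module for a soluble group $G_0$ with $\ell(G_0)\geq m$. Then some $p$-subgroup
$H\leq G_0$ induces $X$ on a subquotient $M_1/M_0\simeq E$ of $M$. By
\eqref{eq:aff}, the $p$-group $M_1\rtimes H$ induces $E\rtimes X$ on
$(M_1\oplus\F_pu)/M_0\simeq\Aff(E)$. Thus
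\begin{equation}
\label{eq:step}
(E\rtimes X,\Aff(E))\ \text{occurs in the $(M\rtimes G_0)$-module $\Aff(M)$.}
\end{equation}
Together with Lemmas~\ref{lem:sol}(a) and \ref{lem:quot}, this proves (c).

Now let $G\leq\GL(V)$ be soluble and irreducible, and choose $\Delta$ as in
Proposition~\ref{prop:perm}. If $\ell(G)\geq m+c$, then $\ell(G^\Delta)\geq m+1$.
By Proposition~\ref{prop:aff} and \eqref{eq:step}, $(E\rtimes X,\Aff(E))$ occurs in
$\F_p[\Delta]$, and hence in $V$. This proves (a).

If $\ell(G)\geq m+c+3$, then $\ell(G^\Delta)\geq m+4$.
Proposition~\ref{prop:double} yields $N\leq G^\Delta$ and an irreducible $N$-module
$M$ with $\ell(N^M)\geq m$ and $M\oplus M\preceq_N\F_p[\Delta]$. Since $(X,E)$
occurs in $M$, the pair $(X,E\oplus E)$ occurs in $M\oplus M$, and hence in $V$.
This proves (b).
\end{proof}

\subsection{Relatively free $p$-groups}
\label{ss:free}
Let $F$ be the free group on $x_1,\dots,x_r$. Let $E_j$ be the quotient of the free
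associative algebra $\F_p\langle t_1,\dots,t_r\rangle$ by the span of the monomials
of degree greater than $j$. Following W.~Magnus, we let $x_i$ act on $E_j$ as left
multiplication by $1+t_i$. The kernel of this action is $D_{j+1}(F)$ (for dimension
subgroups see \cite[Chap.~11, 12]{ddms}). Thus $E_j$ is a faithful module for the
finite $p$-group $\Gamma_j=F/D_{j+1}(F)$. The $r$-generator groups $X$ with
$D_{d+1}(X)=1$ are the quotients of $\Gamma_d$.

\begin{proof}[Proof of Theorem~A]
(a) For $j\geq1$ the submodule $\bigoplus_iE_jt_i$ of $E_j$ is isomorphic to the
direct sum $E_{j-1}^r$ of $r$ copies of $E_{j-1}$, and the quotient is the trivial
module $\F_p$. Taking $u=1$ one obtains
\begin{equation}
\label{eq:magnus}
E_j\simeq\Aff(E_{j-1}^r),\qquad \Gamma_j\leq E_{j-1}^r\rtimes\Gamma_{j-1}.
\end{equation}
Put $s=\lceil\log_2r\rceil$. Applying Theorem~\ref{thm:ops}(b) $s$ times, and then
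Theorem~\ref{thm:ops}(a), we find
\begin{equation}
\begin{aligned}
\lambda(\Gamma_{j-1},E_{j-1}^r)&\leq\lambda(\Gamma_{j-1},E_{j-1})+(c+3)s,\\
\lambda(\Gamma_j,E_j)&\leq\lambda(\Gamma_{j-1},E_{j-1}^r)+c .
\end{aligned}
\end{equation}
Since $\lambda(\Gamma_0,E_0)=1$ and $2\leq c\leq7$, it follows that
\begin{equation}
\lambda(\Gamma_{d-1},E_{d-1}^r)\leq1+(d-1)c+d(c+3)s<(2c+3)ds\leq17ds .
\end{equation}
By Theorem~\ref{thm:ops}(c) and \eqref{eq:magnus}, $G$ involves $\Gamma_d$.

\noindent
(b) Let $G_m$ be the $m$-fold iterated wreath product of the dihedral group of
order $2t$ and degree $t$. Thus $G_0=1$ and
$G_m=C_t^n\rtimes(C_2^n\rtimes G_{m-1})$, where $n=t^{m-1}$ and both actions are
faithful. If $p$ is odd, then $O_p(C_2^n\rtimes G_{m-1})=1$; if $p=2$, then
$O_2(G_{m-1})=1$. In either case \eqref{eq:semi} gives $\ell(G_m)=m$. A Sylow
$p$-subgroup of $G_m$ has order $p^{(t^m-1)/(t-1)}<p^{t^m/2}$.

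On the other hand, $D_d(F)/D_{d+1}(F)$ contains the homogeneous component of
degree $d$ of the free Lie algebra of rank $r$ over $\F_p$. By Witt's formula,
\begin{equation}
\log_p|\Gamma_d|\geq\frac1d\sum_{e\mid d}\mu(e)r^{d/e}\geq\frac{r^d}{2d}.
\end{equation}
So if $G_m$ involves $\Gamma_d$, then $t^m>r^d/d\geq r^{d/3}$.
\end{proof}

\subsection{Unitriangular groups}
\label{ss:ut}
A linear transformation of order $p$ has a Jordan block of size at least $2$, so
$\lambda(\UT_2(\F_p),\F_p^2)=1$. Moreover,
$\UT_{n+1}(\F_p)=\F_p^n\rtimes\UT_n(\F_p)$, with natural module $\Aff(\F_p^n)$. By
Theorem~\ref{thm:ops}(a),
\begin{equation}
\label{eq:ut}
\lambda(\UT_n(\F_p),\F_p^n)\leq c(n-2)+1\qquad\text{for $n\geq2$.}
\end{equation}

\begin{proof}[Proof of Theorem~B]
Apply Theorem~\ref{thm:ops}(c) and \eqref{eq:ut} to $(\UT_{n-1}(\F_p),\F_p^{n-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
By Lemma~\ref{lem:sol}(b), $G$ has a soluble subgroup $S$ with
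$\ell(S/O_p(S))=\ell(G)$. The intersection of the kernels of $S$ on the
$S$-composition factors of $V$ is $O_p(S)$. Hence $\ell(S^{V'})=\ell(G)$ for one of
these factors $V'$, and \eqref{eq:ut} applies to $V'$.
\end{proof}

\subsection{Laws and $p$-central actions}
\label{ss:laws}
Expand the elements of $\F_p[F]$ as power series in the non-commuting variables
$t_i=x_i-1$. The degree of a word $w\neq1$ is the least degree of a monomial
occurring in $w-1$. Write $w=\prod_jx_{i_j}^{a_j}$ with $i_j\neq i_{j+1}$ and
$a_j=p^{v_j}b_j$, $p\nmid b_j$. Then the monomial $\prod_jt_{i_j}^{p^{v_j}}$ has
coefficient $\prod_jb_j\neq0$. Hence the degree of $w$ is at most its length.

\begin{lemma}
\label{lem:ident}
Let $f\in\F_p[F]$, and assume that a monomial of degree $d$ occurs in the expansion
of $f$. Then $f(g_1,\dots,g_r)$ is a non-zero matrix for some
$g_1,\dots,g_r\in\UT_{d+1}(\F_p)$.
\end{lemma}

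\begin{proof}
Let the monomial be $t_{i_1}\cdots t_{i_d}$. Put $g_i=1+\sum_{j:\,i_j=i}e_{j,j+1}$,
where the $e_{j,j+1}$ are matrix units. The $(1,d+1)$-entry of $f(g_1,\dots,g_r)$
is the coefficient of this monomial.
\end{proof}

The module used for part (b) below is taken from the arguments in \cite{gw} and
\cite{kh1}.

\begin{proof}[Proof of Theorem~D]
(a) By Lemma~\ref{lem:ident} for $f=w-1$, the group $G$ does not involve
$\UT_{\delta+1}(\F_p)$. If $\delta=1$, this means that $P=1$. If $\delta\geq2$,
Theorem~B gives $\ell(G)\leq c(\delta-2)+1\leq c(\delta-1)$.

\noindent
(b) We may assume that $O_{p'}(G)=1$ and that $R=O_p(G)\neq1$. Then
$C_G(R)\leq R$. Put $T=\Omega_1(R)$ if $p$ is odd, and $T=\Omega_2(R)$ if $p=2$. A
$p'$-automorphism of $R$ which centralizes $T$ is trivial
(see \cite[Kap.~IV, Satz~5.12]{hup}). Hence $G/R$ acts faithfully on the direct sum
$V$ of the $G$-composition factors of $T/\Phi(T)$. By hypothesis, $f=(w-1)^k$
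annihilates $V$ whenever elements of $P$ are substituted for the variables. The
expansion of $f$ begins in degree $k\delta$ exactly, because the free associative
algebra has no zero divisors. By Lemma~\ref{lem:ident} and Sylow's theorem, the
natural module of $\UT_{k\delta+1}(\F_p)$ does not occur in $V$. Theorem~C now
gives $\ell(G)-1=\ell(G/R)\leq c(k\delta-1)$.
\end{proof}

\subsection{Arbitrary finite groups}
\label{ss:all}

\begin{proof}[Proof of Theorem~E]
Let $G$ be a group which does not involve $X$, and let $L$ be the largest
$p$-length of a $p$-soluble subgroup of $G$. By Theorem~A,
$L\leq17d\lceil\log_2r\rceil-1$. By \cite[Thm.~1.1]{ks2}, the non-$p$-soluble length
of $G$ is at most $L$ if $p$ is odd, and at most $2L+1$ if $p=2$.
\end{proof}

\end{document}
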